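# Lanczos is optimal in subquadratic space: pass and round lower bounds for eigenvectors, linear systems and streaming PCA

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lanczos method finds the top eigenvector of a $d$-dimensional data set with relative eigengap $\gamma$ in $O(\gamma^{-1/2}\log d)$ passes. We prove that every algorithm with at most $\gamma d^{2-\delta}$ bits of memory needs this many passes. The bound also holds for rounds of two-party communication, where we determine the leading constant.

We then prove that linear systems and distributed quadratic minimization need $\Omega(\sqrt\kappa\log(1/\epsilon))$ rounds, with no structural assumption on the protocol. This answers a question of Arjevani and Shamir from 2015. Finally, we determine the one-pass sample complexity of PCA in the Gaussian spike model. It exceeds the offline complexity by a factor $\log d$ at constant accuracy.

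All three lower bounds come from one information inequality, which we derive from the Busemann–Straus–Grinberg inequality of integral geometry.

## 1. Introduction

Let $A\in\mathbb R^{n\times d}$. Let $\lambda_1\ge\lambda_2$ be the largest eigenvalues of $A^\top A$, let $v_1$ be its top eigenvector, and put $\mathrm{gap}=1-\lambda_2/\lambda_1$.

Jin, Kakade, Musco, Netrapalli and Sidford [1] pursued two goals. One was to avoid the $\mathrm{gap}^{-1/2}\log d$ sweeps through the data that Lanczos makes. They achieved this for tall matrices by sampling rows at random. The other was to match offline statistical accuracy with a streaming algorithm. They achieved this from a warm start.

We ask what an arbitrary small-memory algorithm can achieve without random access and without a warm start.

### Models

A *streaming algorithm* reads the rows in the given order $p$ times and keeps $s$ bits between rows. Its output is a function of its final state.

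In a *protocol*, the input is split between Alice and Bob. They exchange $r$ alternating messages of $s$ bits each, and then a designated player produces the output.

In both models, local computation is any measurable function and public randomness is free. A $p$-pass algorithm gives a protocol with $r\le 2p$, so round lower bounds imply pass lower bounds.

### Previous results

**Restricted access to the matrix.** Simchowitz, El Alaoui and Recht [2] proved that $\Omega(\gamma^{-1/2}\log d)$ matrix–vector products are needed at gap $\gamma$; see also [3]. Dereziński, Epperly and Meyer [4] proved the analogous tight bound for linear systems. For $k$ general linear measurements per round, Kacham and Woodruff [5] proved a bound of $\Omega(\log(d^2/k)/\log\log d)$ rounds. These results do not apply to algorithms that see the rows and process them nonlinearly.

**Unrestricted algorithms.** Quadratic space bounds are known for one pass [6, 7, 8]. Quadratic communication is needed to solve linear systems exactly [9]. For approximate solutions with many rounds, the bounds in [10, 11] are near-linear in $d$. To my knowledge, no pass or round bound polynomial in $1/\gamma$ or in the condition number was known once $s$ is large enough to hold a few vectors.

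**Distributed optimization.** Arjevani and Shamir [12] proved a bound of $\Omega(\sqrt\kappa\log(1/\epsilon))$ rounds under a linear-span assumption on the algorithm. Without that assumption they treated one round. They posed assumption-free multi-round bounds as an open problem.

**Streaming PCA.** Oja's algorithm matches the offline sample complexity up to logarithmic factors [13]. From a random start, it and related stochastic gradient methods need order $d\log d$ samples [14, 15]. Those lower bounds concern specific algorithms. General memory–sample bounds are known for other questions, such as high-precision regression [16, 17] and sparse PCA [18].

### New results

Say that an algorithm *finds* a unit vector $v$ if, with probability at least $2/3$, it outputs a unit vector $w$ with $\langle w,v\rangle^2\ge1/2$.

Let $r^*(d,\gamma,s)$ be the least number of messages needed to find $v_1$ for every $A$ with gap at least $\gamma$, at most $d+1$ rows, and integer entries bounded by $d^5$.

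**Theorem 1 (top eigenvector).**

(a) For $0<\gamma\le1/144$ and $s\ge d$,
$$r^*(d,\gamma,s)\ \ge\ \frac1{8\sqrt\gamma}\,\ln\frac{\gamma d^2}{125\,s}.$$

(b) Fix $\tau\in(0,1)$. Let $s=\lceil d^{1+\tau}\rceil$, and let $\gamma\to0$ with $\gamma=d^{-o(1)}$. Then
$$r^*(d,\gamma,s)=(1+o(1))\,\frac{\ln(d^2/s)}{4\sqrt\gamma},$$
and block Lanczos attains this value.

Lanczos needs only polylogarithmic precision [19]. So for fixed $\delta>0$ and $d\,\mathrm{polylog}\,d\le s\le\gamma d^{2-\delta}$, the pass complexity is $\Theta(\gamma^{-1/2}\log d)$. Taking $\gamma=2\epsilon$ gives the same lower bound for the objective $\|Aw\|^2\ge(1-\epsilon)\lambda_1$ used in [1].

The lower bound is unchanged if each player repeats their rows until $n\ge d/\gamma^2$. On such inputs the algorithm of [1] does the work of only polylogarithmically many passes. Its random access to the rows is therefore essential.

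**Theorem 2 (linear systems and quadratics).** There are absolute constants $c,\kappa_0>0$ with the following property. Let $\kappa\ge\kappa_0$, $0<\epsilon\le1/16$ and $\Lambda=\sqrt\kappa\ln(1/\epsilon)$. Let $D\ge\Lambda^6$ and $s\le D^2/\Lambda^5$. Consider either problem in $\mathbb R^D$:

1. The players hold the rows of a square system $Az^*=b$, where $A$ has singular values in $[\kappa^{-1/2},1]$.
2. Player $j$ holds $F_j(z)=\frac12z^\top H_jz-b_j^\top z$, where $H_j$ has eigenvalues in $[\kappa^{-1},1]$, and $z^*$ minimizes $F_1+F_2$.

Suppose that whenever $\|z^*\|\le1$, a protocol outputs a point within $\epsilon$ of $z^*$ with probability at least $2/3$. Then $r\ge c\sqrt\kappa\ln(1/\epsilon)$.

This matches conjugate gradients and accelerated gradient descent. It also gives assumption-free versions of other rates in [12], in polynomially large dimension:

- Scaling problem 2 gives $\Omega(\sqrt{\delta/\lambda}\log(1/\epsilon))$ rounds for $\lambda$-strongly convex quadratics with $\delta$-close Hessians, when $\delta/\lambda\ge\kappa_0$.
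- Taking $F_j=\frac12\|A_jz-b_j\|^2$ in problem 1, with $\kappa\asymp1/\eta$, gives $\Omega(\eta^{-1/2})$ rounds for smooth convex minimization to error $\eta$.
- Taking $F_j=\|A_jz-b_j\|$, with $\kappa\asymp1/\eta^2$, gives $\Omega(1/\eta)$ rounds for Lipschitz convex minimization.

**Theorem 3 (Gaussian spike model).** There is an absolute constant $c>0$ with the following property. Let $0<\gamma\le c$ and $d\le s\le cd^2$. Let the $n$ rows be independent samples from $N(0,\mathrm{Id}+\beta xx^\top)$, where $\beta=\gamma/(1-\gamma)$, so that the population gap is $\gamma$. If a $p$-pass algorithm finds $x$ for every unit vector $x$, then
$$pn\ \ge\ c\,\frac d{\gamma^2}\,\ln\frac{d^2}s .$$

Moreover, fix $\delta>0$, let $\epsilon\le1/2$, and suppose $Cd\log\frac d{\gamma\epsilon}\le s\le d^{2-\delta}$. Then the one-pass sample complexity of achieving $\langle w,x\rangle^2\ge1-\epsilon$ with probability $2/3$ is
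$$\Theta\!\left(\frac d{\gamma^2}\Big(\log d+\frac1\epsilon\Big)\right).$$

With unlimited memory the answer is $\Theta(d/(\gamma^2\epsilon))$. The extra term is the price of a warm start.

### The idea

Hide a random unit vector $x$, and give each player a random subspace containing it. We show that a player whose subspace has codimension $\lambda d$ can contribute at most a $\lambda$ fraction of the transcript's information about $x$. The additive error is the number of bits sent, divided by $d$.

For two players with $\lambda$ slightly above $1/2$, neither can get far ahead of the other, so information grows slowly. The exact constant matters here: losing any constant factor would destroy the dependence on the gap.

Tracking information about a planted vector round by round follows the plan of [2]. The spherical Radon transform was used in communication complexity by Klartag and Regev [20].

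## 2. The information inequality

Information is measured in nats, and $c,C$ denote absolute constants. Let $\sigma$ be the uniform probability measure on $S^{d-1}$. For a subspace $E$, let $\sigma_E$ be the uniform probability measure on $S^{d-1}\cap E$. Throughout the lower bound proofs, $x\sim\sigma$.

We use the following classical result [21]. This functional form is stated in [22, §3.1].

**Busemann–Straus–Grinberg inequality.** Let $E$ be a uniformly random $k$-dimensional subspace of $\mathbb R^d$, with $0<k<d$. For every bounded measurable $f\ge0$,
$$\Big(\mathbb E\Big[\Big(\int f\,d\sigma_E\Big)^d\Big]\Big)^{1/d}\le\Big(\int f^{d/k}\,d\sigma\Big)^{k/d}.\tag{1}$$

We also use the Donsker–Varadhan formula, in which $\varphi$ ranges over bounded measurable functions:
$$\mathrm{KL}(P\|Q)=\sup_\varphi\big(\mathbb E_P\varphi-\ln\mathbb E_Qe^\varphi\big).\tag{2}$$

Call an observation $Y$ of $x$ **$(\alpha,K)$-diffuse** if, for every bounded measurable $f\ge0$,
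$$\big\|\mathbb E[f(x)\mid Y]\big\|_{L^d}\le K\,\|f\|_{L^{1/\alpha}(\sigma)}.$$

Let $E$ be a uniformly random $k$-dimensional subspace containing $x$. Then $E$ is marginally uniform, and $x$ has law $\sigma_E$ given $E$. So (1) says that $E$ is $(k/d,1)$-diffuse.

The next lemma is an instance of the standard duality between norm inequalities and entropy inequalities [23].

**Lemma 4.** If $Y$ is $(\alpha,K)$-diffuse and $W$ is jointly distributed with $(x,Y)$ in any way, then
$$\alpha I(x;W)\le I(x;W\mid Y)+\frac1dI(Y;W)+\ln K.$$

*Proof.* Fix a value $w$ of $W$ and a bounded function $\varphi$. Put $g(Y)=\mathbb E[e^{\alpha\varphi(x)}\mid Y]$. Applying (2) conditionally on $Y$ gives
$$\alpha\,\mathbb E[\varphi(x)\mid w]\le\mathbb E\big[\mathrm{KL}(P_{x|Y,w}\|P_{x|Y})\mid w\big]+\mathbb E[\ln g(Y)\mid w].$$
Applying (2) to $d\ln g$, and then diffuseness, gives
$$\mathbb E[\ln g(Y)\mid w]\le\frac1d\mathrm{KL}(P_{Y|w}\|P_Y)+\ln K+\alpha\ln\int e^\varphi d\sigma .$$
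Combine the two inequalities and move the last term to the left. By (2), the supremum of the left side over $\varphi$ is $\alpha\,\mathrm{KL}(P_{x|w}\|\sigma)$. Now average over $w$. ∎

Consider players with inputs $Y_1,\dots,Y_m$ and a public hint $Z$, all independent given $x$. The hint may be absent. In a fixed order, the players broadcast $s$-bit messages $M_1,M_2,\dots$. By averaging we may fix the public randomness, so each message is a function of the sender's input, the hint and the earlier messages.

Define
$$\Pi_t=(Z,M_1,\dots,M_t),\qquad I_t=I(x;\Pi_t),\qquad \Delta_t=I(x;M_t\mid\Pi_{t-1})=I_t-I_{t-1}.$$
We assume $I_0<\infty$. The **contribution** $u_{j,t}$ of player $j$ is the sum of $\Delta_i$ over the messages $i\le t$ sent by $j$.

**Lemma 5 (share inequality).** If $Y_j$ is $(\alpha,K)$-diffuse, then for every $t$,
$$u_{j,t}\le(1-\alpha)I_t+\frac{I_0+ts}d+\ln K.$$

*Proof.* Given $(x,Z)$, the set of inputs producing any specified messages is a product set. Hence the inputs remain independent given $(x,\Pi_i)$, for every $i$.

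If $j$ sends $M_i$, then $I(x;M_i\mid\Pi_{i-1},Y_j)=0$. Otherwise $M_i$ is independent of $Y_j$ given $(x,\Pi_{i-1})$, and so
$$I(x;M_i\mid\Pi_{i-1},Y_j)\le I(x,Y_j;M_i\mid\Pi_{i-1})=\Delta_i .$$
In the same way, $I(x;Z\mid Y_j)\le I_0$. The chain rule now gives
$$I(x;\Pi_t\mid Y_j)\le I_t-u_{j,t}.$$
Also $I(Y_j;\Pi_t)\le I(Y_j;Z)+ts\le I_0+ts$. Apply Lemma 4 with $W=\Pi_t$. ∎

Finally, information bounds overlap. The even moments of $\sqrt d\,x_1$ are at most those of a standard Gaussian, so $\int e^{dx_1^2/4}d\sigma\le\sqrt2$. By (2), every unit vector $w$ determined by $\Pi_t$ satisfies
$$\mathbb E\langle w,x\rangle^2\le\frac{4I_t+2}d.\tag{3}$$

## 3. The top eigenvector

### 3.1 The planted intersection problem

Let $0<\theta\le1/4$ and $d\ge8$. Let $k$ be the least integer with $k\ge(1-\theta)^2(d-k)$. Then $d/3\le k\le\lceil d/2\rceil$.

Given $x$, Alice and Bob receive independent, uniformly random $k$-dimensional subspaces $E_A$ and $E_B$ containing $x$. Write $P_A$ and $P_B$ for the orthogonal projections onto them.

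**Proposition 6.** Let $s\ge d$. Suppose the players share a hint $Z$, independent of the subspaces given $x$, with $I(x;Z)=I_0$. If either player outputs a unit vector $w$ after $r$ messages, then
$$\mathbb E\langle w,x\rangle^2\le150\,(1-\theta)^{-2r}\Big(\frac s{\theta^2d^2}+\frac{I_0}{\theta d}\Big).$$

*Proof.* Put $\rho=(1-\theta)^{-2}\le16/9$. Let $u_t$ be the contribution, up to time $t$, of the sender of $M_t$, and let $u_0=0$. Since the players alternate, $I_t=I_0+u_t+u_{t-1}$.

Lemma 5 with $\alpha=k/d$ and $K=1$ rearranges to
$$u_t\le\frac{d-k}k(u_{t-1}+I_0)+\frac{I_0+ts}k\le\rho\,u_{t-1}+3I_0+\frac{3ts}d .$$
Put $B=I_0/\theta+s/(\theta^2d)$, and note that $B\ge16$. We have $\sum_{t\ge1}\rho^{-t}\le1/\theta$ and $\sum_{t\ge1}t\rho^{-t}\le1/\theta^2$. Hence $u_t\le3\rho^tB$ and $I_t\le7\rho^tB$.

It remains to make the output public. Take a public, uniformly random rotation $O$, and let the output player send the $d$ bits $\operatorname{sign}(Ow)$. This adds at most two messages.

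The unit vector $\hat w=O^\top\operatorname{sign}(Ow)/\sqrt d$ satisfies $\mathbb E_O\hat w=c_dw$, where $c_d=\sqrt d\int|x_1|\,d\sigma\ge\sqrt{2/\pi}$. By Jensen's inequality and (3),
$$\mathbb E\langle w,x\rangle^2\le\frac\pi2\,\mathbb E\langle\hat w,x\rangle^2\le\frac\pi2\cdot\frac{29\rho^{r+2}B}d\le\frac{150\rho^rB}d.\qquad∎$$

Let $\phi$ be the smallest principal angle between $E_A\cap x^\perp$ and $E_B\cap x^\perp$.

**Lemma 7.** With probability at least $0.999$, $\sin\phi\ge\theta-10/\sqrt d$.

*Proof.* We use Gordon's theorem [24]. Let $G$ be a standard Gaussian matrix with $k'$ rows. Let $\mathcal S$ be a closed set of unit vectors, with Gaussian width $\omega=\mathbb E\max_{y\in\mathcal S}\langle g,y\rangle$. Then
$$\Pr\Big[\min_{y\in\mathcal S}\|Gy\|\le\sqrt{k'-1}-\omega-t\Big]\le e^{-t^2/2}.$$

Condition on $x$ and $E_A$, and work inside $x^\perp$. The subspace $E_B\cap x^\perp$ is distributed as $\ker G$ with $k'=d-k\ge d/4$.

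We may assume $\theta'=\theta-10/\sqrt d>0$. Let $\mathcal S$ consist of the unit vectors within distance $\theta'$ of $E_A\cap x^\perp$. Then $\omega\le\sqrt{k-1}+\theta'\sqrt{k'}$. Minimality of $k$ gives $\sqrt{k-1}\le(1-\theta)\sqrt{k'+1}$. Therefore
$$\sqrt{k'-1}-\omega\ge-1+(\theta-\theta')\sqrt{k'}\ge4 .$$
So $\ker G$ misses $\mathcal S$ with probability at least $1-e^{-8}$. ∎

### 3.2 Proof of Theorem 1

**Lower bound.** We may assume $\gamma d^2>125s$, which implies $\gamma>125/d$. Put
$$\theta=2\sqrt\gamma+11/\sqrt d\le3\sqrt\gamma\le1/4.$$

Each player uses an orthonormal basis of their subspace as their rows. There are $2k\le d+1$ rows, and $A^\top A=P_A+P_B$. This matrix has top eigenvector $x$, with $\lambda_1=2$ and $\lambda_2=1+\cos\phi$. On the event of Lemma 7,
$$\mathrm{gap}=\frac{1-\cos\phi}2\ge\frac{\sin^2\phi}4\ge\gamma+\frac1{4d}.$$

The players round their entries to multiples of $d^{-5}$. This changes $A^\top A$ by at most $3d^{-4}$ in norm. By the Weyl and Davis–Kahan inequalities, the gap stays at least $\gamma$ and the top eigenvector moves by $O(d^{-3})$. Multiplying by $d^5$ makes the entries integers.

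A correct protocol thus has $\mathbb E\langle w,x\rangle^2\ge0.3$. Proposition 6, with no hint, gives
$$(1-\theta)^{-2r}\ge\frac{\theta^2d^2}{500s}\ge\frac{\gamma d^2}{125s},
\qquad\text{so}\qquad r\ge\frac{1-\theta}{2\theta}\ln\frac{\gamma d^2}{125s}.$$
This proves (a). In the regime of (b), $\theta=(2+o(1))\sqrt\gamma$, so it also proves the lower bound there.

**Upper bound in (b).** This is the standard block Krylov analysis, with bits counted. Write $M=A^\top A=M_A+M_B$, where each player knows one summand. Let $V$ be a public random $d\times\ell$ sign matrix.

In message $t$, the sender $j$ transmits $M^{t-1}V$ and $M_jM^{t-1}V$ exactly. The receiver can then compute $M^tV$. After $q+1$ messages, the receiver maximizes the Rayleigh quotient over the column span of $V,MV,\dots,M^qV$. Each message has $O(d\ell q\log d)$ bits. We will have $q=d^{o(1)}$, so we can take $\ell=d^{\tau-o(1)}$.

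With probability $1-o(1)$, we have $\|V^\top v_1\|^2\ge\ell/2$ and $\|V\|^2=O(d)$. Then $y=VV^\top v_1$ satisfies $\tan^2\angle(y,v_1)\le Cd/\ell$.

Apply to $y$ the degree-$q$ Chebyshev polynomial in $M$ for the interval $[0,(1-\gamma)\lambda_1]$. This divides the tangent by at least $\frac12(1+2\sqrt\gamma)^q$. The squared tangent is therefore at most $\gamma/2$ for
$$q=\left\lceil\frac{\ln(8Cd/(\ell\gamma))}{2\ln(1+2\sqrt\gamma)}\right\rceil=(1+o(1))\frac{\ln(d^2/s)}{4\sqrt\gamma}.$$
The output then has Rayleigh quotient at least $(1-\gamma/2)\lambda_1$, which forces $\langle w,v_1\rangle^2\ge1/2$. ∎

## 4. Linear systems: proof of Theorem 2

We show that a fast solver would violate Proposition 6. The reduction encodes a long product of reflections in a linear system. It combines the odd–even chain of [12] with the damped clock construction of [25].

We take $\kappa_0$, and hence $\Lambda$, sufficiently large. Set
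$$\theta=1/\Lambda,\quad N=\lceil6\Lambda\rceil,\quad h=\lceil2\ln\Lambda\rceil,\quad L=2Nh,\quad d=\lfloor D/(L+1)\rfloor .$$
Then $L=O(\Lambda\ln\Lambda)$ and $d\ge\Lambda^4$.

Take the planted intersection problem with these values of $d$ and $\theta$. Use the hint $Z=\theta x+g/\sqrt d$, where $g$ is a standard Gaussian vector. Comparing with $N(0,\mathrm{Id}/d)$ gives $I_0\le\theta^2d/2$. By Lemma 7 and Gaussian concentration, with probability at least $0.99$,
$$\sin\phi\ge\theta/2,\qquad\|Z\|\le2,\qquad\langle Z,x\rangle\ge\theta/2.\tag{4}$$
Assume (4) in Steps 1–3.

**Step 1: products of reflections reveal $x$.** Let $R_t=2P_A-\mathrm{Id}$ for odd $t$, and $R_t=2P_B-\mathrm{Id}$ for even $t$. Put $y_0=Z$, $y_t=R_ty_{t-1}$ and $U=R_2R_1$. Then
$$\tfrac12(y_{2i}+y_{2i+1})=P_AU^iZ.$$
Define the polynomial
$$\psi(\zeta)=\Big(\frac1N\sum_{i=0}^{N-1}\zeta^i\Big)^h.$$
Its coefficients are nonnegative and sum to one. So $P_A\psi(U)Z$ is a known convex combination of $y_0,\dots,y_L$.

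By Jordan's decomposition for two projections, $x^\perp$ is an orthogonal sum of lines and planes invariant under both $P_A$ and $P_B$. On each piece, either $P_A=0$, or $U$ has eigenvalues $e^{\pm2\mathrm i\phi'}$ for a principal angle $\phi'\in[\phi,\pi/2]$. In the second case,
$$|\psi(e^{\pm2\mathrm i\phi'})|\le(N\sin\phi')^{-h}\le3^{-h}\le\theta^2 .$$
Since $U$ is orthogonal and $Ux=x$, it follows that
$$\|P_A\psi(U)Z-\langle Z,x\rangle x\|\le2\theta^2.$$

Knowing every $y_t$ to within $\theta^2$ therefore gives a vector within $3\theta^2$ of $\langle Z,x\rangle x$. By (4), its normalization $w$ satisfies $\langle w,x\rangle^2\ge1/2$.

**Step 2: the linear system.** Put $\mu=1-3/\sqrt\kappa$. Consider the equations
$$z_0=Z,\qquad z_t-\mu R_tz_{t-1}=0\quad(1\le t\le L).$$
The solution is $z_t^*=\mu^ty_t$, and $\|z^*\|\le\varrho_0:=2\sqrt{L+1}$.

Each equation is known to one of the players. The matrix is the identity minus a matrix of norm $\mu$, so its singular values lie in $[1-\mu,2]$. Dividing by $2$ gives a system of the kind in problem 1.

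For problem 2, expand the squared residual of the undivided system as
$$\mu\sum_{t=1}^L\|z_t-R_tz_{t-1}\|^2+\sum_{t=0}^Lc_t\|z_t\|^2-2\langle Z,z_0\rangle+\|Z\|^2 .$$
Here $c_0=1-\mu+\mu^2$, $c_L=1-\mu$, and all other $c_t$ equal $(1-\mu)^2$. So every $c_t$ lies in $[9/\kappa,1]$.

Give the odd terms of the first sum to Alice and the even terms to Bob. Give each player half of everything else. Each player's quadratic form then has eigenvalues in $[9/(2\kappa),5/2]$. Dividing both functions by $6$ gives Hessians as in problem 2.

In both problems, pad to dimension $D$ with decoupled coordinates whose solution is zero.

**Step 3: iterative refinement.** Put $\varrho_i=(4\epsilon)^i\varrho_0$. The players maintain a public point $z^{(i)}$ with $\|z^{(i)}-z^*\|\le\varrho_i$, starting from $z^{(0)}=0$.

By Step 1, it suffices to reach $\varrho_J\le\theta^2\mu^L$. We have $4\epsilon\le\sqrt\epsilon$ and
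$$\ln\frac{\varrho_0}{\theta^2\mu^L}=O\big(\ln\Lambda+L/\sqrt\kappa\big)=O\big(\ln\Lambda\cdot\ln(1/\epsilon)\big).$$
So $J=O(\ln\Lambda)$ stages suffice.

In stage $i$, each player locally changes their right-hand side or linear term so that the solution becomes $e=(z^*-z^{(i)})/\varrho_i$. Note that $\|e\|\le1$. They run $O(\ln\Lambda)$ independent copies of the assumed protocol in parallel. With probability at least $1-1/(100J)$, more than half of the outputs lie within $\epsilon$ of $e$.

The output player selects an output that lies within $2\epsilon$ of more than half of the outputs. This point is within $3\epsilon$ of $e$. The player rounds it to a fixed $\epsilon$-net of the ball of radius $2$ and announces the result $\hat e$, using $O(D\ln(1/\epsilon))$ bits. Then $z^{(i+1)}=z^{(i)}+\varrho_i\hat e$ is within $\varrho_{i+1}$ of $z^*$.

**Step 4: counting.** The resulting protocol has $\mathbb E\langle w,x\rangle^2\ge1/3$. It uses at most $J(r+4)$ messages, each of length
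$$s'=O\big(s\ln\Lambda+D\ln(1/\epsilon)\big)=O\big(D^2\ln\Lambda/\Lambda^5\big).$$
Hence $s'/(\theta^2d^2)=O(\ln^3\Lambda/\Lambda)$. Also $I_0/(\theta d)\le1/(2\Lambda)$. For large $\Lambda$, Proposition 6 gives
$$\tfrac13\le e^{3J(r+4)/\Lambda}\,\Lambda^{-1/2}.$$
So $J(r+4)=\Omega(\Lambda\ln\Lambda)$, and therefore $r=\Omega(\Lambda)$. ∎

## 5. The Gaussian spike model

We show that a block of $cd/\gamma^2$ samples is diffuse. The reason is that its posterior is dominated by a mixture of uniform measures on subspheres.

**Lemma 8.** Let $d\ge8$. Let $H=H(Y)$ be a symmetric matrix with $\|H\|\le1/8$, whose law is invariant under orthogonal conjugation. Suppose the posterior of $x$ given $Y$ is
$$p_H(dx)\propto\exp\big(\tfrac d2x^\top Hx\big)\,\sigma(dx).$$
Then $Y$ is $(1/3,2)$-diffuse.

*Proof.* Put $k=\lfloor d/2\rfloor$ and $k'=d-k$. Fix $H$, and let $y(x)=x^\top Hx$ and $\bar y=\int y\,dp_H$. Define
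$$Q=\mathrm{Id}-\frac d{k'}(H-\bar y\,\mathrm{Id})\succeq\tfrac12\mathrm{Id},\qquad q_H(dx)\propto(x^\top Qx)^{-k'/2}\sigma(dx).$$

*Claim 1: $p_H\le2q_H$.* Put $\zeta=\frac d{k'}(y-\bar y)$. Then $|\zeta|\le1/2$ and $x^\top Qx=1-\zeta$. The inequalities $\zeta\le-\ln(1-\zeta)\le\zeta+\zeta^2$ give
$$e^{d(y-\bar y)/2}\le(x^\top Qx)^{-k'/2}\le e^{d(y-\bar y)/2}\,e^{d(y-\bar y)^2}.$$
After normalizing, this shows that $p_H\le q_H\cdot\int e^{d(y-\bar y)^2}dp_H$.

To bound the integral, we use the Bakry–Émery criterion with Herbst's argument [26]. For a probability measure proportional to $e^{-V}$ with $\mathrm{Ric}+\mathrm{Hess}\,V\ge a>0$, every centered $b$-Lipschitz function is subgaussian with variance proxy $b^2/a$.

The sphere has $\mathrm{Ric}=d-2$. The function $y$ is $\frac14$-Lipschitz, and its spherical Hessian has norm at most $4\|H\|\le\frac12$. For $V=-dy/2$ we may therefore take $a=d/2$, which gives variance proxy $v=1/(8d)$. Hence
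$$\int e^{d(y-\bar y)^2}dp_H\le(1-2dv)^{-1/2}<2 .$$

*Claim 2: $q_H$ is a mixture of measures $\sigma_E$ with $\dim E=k$.* This is the known fact that ellipsoids are generalized intersection bodies; we include the proof. Let $F$ be a uniformly random $k$-dimensional subspace. Polar coordinates give, for $g\ge0$,
$$\mathbb E_F\int_Fg=c_{d,k}\int_{\mathbb R^d}g(z)\|z\|^{-k'}dz .$$
Apply this to $z\mapsto g(Q^{-1/2}z)$ and change variables on both sides. Writing $\mathcal J(F)$ for the Jacobian of $Q^{-1/2}$ on $F$, we get
$$\mathbb E_F\Big[\mathcal J(F)^{-1}\int_{Q^{-1/2}F}g\Big]\propto\int_{\mathbb R^d}g(z)(z^\top Qz)^{-k'/2}dz .$$
Now take $g(z)=f(z/\|z\|)\mathbf 1_{\|z\|\le1}$. This shows that $q_H=\int\sigma_E\,\nu_H(dE)$, where $\nu_H$ is the law of $Q^{-1/2}F$ after reweighting $F$ by $\mathcal J(F)^{-1}$.

*Conclusion.* The map $H\mapsto\nu_H$ commutes with rotations. So if we draw $H$ and then $E\sim\nu_H$, the subspace $E$ is uniform. By the two claims, Jensen's inequality and (1),
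$$\mathbb E\Big(\int f\,dp_H\Big)^d\le2^d\,\mathbb E\Big(\int f\,d\sigma_E\Big)^d\le2^d\|f\|_{d/k}^d\le2^d\|f\|_3^d .\qquad∎$$

### Proof of Theorem 3

Let $\Sigma=\mathrm{Id}+\beta xx^\top$. We use a standard covariance estimate [27]. For $N\ge d$ samples, the empirical covariance $\hat\Sigma$ satisfies
$$\|\hat\Sigma-\Sigma\|\le C\sqrt{d/N}\quad\text{with probability at least }1-2e^{-d}.\tag{5}$$

**The bound on $pn$.** Draw $x\sim\sigma$. Put $n_0=\lfloor c_1d/\gamma^2\rfloor$ for a small absolute constant $c_1$. Taking $c$ small ensures that $n_0\ge d$ and that $d$ is large. Split the stream into $m=\lceil n/n_0\rceil$ blocks, and pad the last block with samples that the algorithm ignores.

Since $\Sigma^{-1}=\mathrm{Id}-\gamma xx^\top$, the posterior of $x$ given one block $a_1,\dots,a_{n_0}$ is $p_H$, where
$$H=\frac\gamma d\Big(\sum_ia_ia_i^\top-n_0\,\mathrm{Id}\Big).$$
By (5), with probability at least $1-2e^{-d}$,
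$$\|H\|\le C\gamma\sqrt{n_0/d}+\gamma\beta n_0/d\le C\sqrt{c_1}+2c_1\le1/8.$$

If $m>\ln d$, then $n\ge\frac12n_0\ln d$ and we are done. Otherwise, condition every block on the event $\|H\|\le1/8$. This changes the joint law by at most $2e^{-d}\ln d$ in total variation, so the algorithm still achieves $\mathbb E\langle w,x\rangle^2\ge1/4$.

The event is rotation invariant, so its probability does not depend on $x$. After conditioning, $x$ is therefore still uniform, the blocks are still independent given $x$, and the posteriors are unchanged. By Lemma 8, each block is $(1/3,2)$-diffuse.

Give each block to a player. The players simulate the algorithm by broadcasting its state after each block. Lemma 5, applied to the sender of message $t$, gives
$$I_t-I_{t-1}\le\tfrac23I_t+ts/d+\ln2 .$$
Thus $I_t\le3I_{t-1}+6ts/d$. Since $I_0=0$, we get $I_T\le\frac92\,3^Ts/d$. If the simulation uses $T$ messages, then (3) gives
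$$\tfrac14\le20\cdot3^T\,s/d^2.\tag{6}$$

If $m=1$, a single player can run all the passes and broadcast only the final state. Then $T=1$, which contradicts (6) for small $c$. So $m\ge2$, and hence $n\ge mn_0/2$. Taking $T=pm$ in (6) gives
$$pn\ge\frac{n_0}2\log_3\frac{d^2}{80s}=\Omega\Big(\frac d{\gamma^2}\ln\frac{d^2}s\Big).$$

**One-pass sample complexity.** For $s\le d^{2-\delta}$, the bound just proved is $\Omega(d\gamma^{-2}\log d)$. The standard Fano bound $\Omega(d/(\gamma^2\epsilon))$ holds without any memory restriction [28]. Together they give the lower bound.

For the upper bound, we use a shifted form of the noisy power method [29]. Start from a random unit vector $v$. Repeatedly replace $v$ by the normalization of
$$(\hat\Sigma-\mathrm{Id})v=\beta\langle v,x\rangle x+\xi,\qquad\xi=(\hat\Sigma-\Sigma)v,$$
using $N=C_1d/\beta^2$ fresh samples each time.

Suppose $|\langle v,x\rangle|\ge\ell$. By (5), $\|\xi\|\le\beta/10$ except with probability $2e^{-d}$. Also $\mathbb E\langle\xi,x\rangle^2=O(1/N)$, so Chebyshev's inequality gives $|\langle\xi,x\rangle|\le\beta\ell/2$ except with probability $O(1/(C_1d\ell^2))$. When both bounds hold, the new overlap is at least
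$$\frac{5\ell}{\sqrt{1+25\ell^2}}\ge\min(2\ell,1/2).$$

Initially we may take $\ell=1/(100\sqrt d)$, with probability $0.99$. The Chebyshev failure probabilities form a geometric series with sum $O(1/C_1)$. So for large $C_1$, the overlap reaches $1/2$ within $O(\log d)$ steps with probability at least $0.9$.

By (5), one more step with $O(d/(\beta^2\epsilon))$ samples gives $\langle v,x\rangle^2\ge1-\epsilon$. The algorithm stores two vectors. With $O(\log\frac d{\gamma\epsilon})$ bits per coordinate, the rounding errors are absorbed into $\xi$. ∎

## 6. What remains open

Theorem 1 gives at most order $d/\sqrt s$ passes, which is about $\sqrt d$ for near-linear memory. Whether smaller gaps force nearly $d$ passes is open. The theorem concerns finding the eigenvector, and it does not cover estimating the eigenvalue alone. It also uses a worst-case split of the rows, so it does not decide whether the random-access running times of [1] are optimal.
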